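\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcounter{cclaim}
\newtheorem{claim}[cclaim]{Claim}
\newenvironment{claimproof}{}{\hspace*{\fill}$\diamond$\par\vspace{2mm}}

\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}
\title{\textbf{The connectivity needed to pack $T$-connectors, up to an
    additive constant}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  According to a conjecture of West and Wu, a graph in which a set $T$
  of terminals is $3k$-edge-connected has $k$ edge-disjoint
  $T$-connectors. \v{C}ada, Kabela, Kaiser and Vr\'ana found
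  counterexamples for $k=1$ and for even $k$. We show that the
  conjecture fails for every positive integer $k$, but that it becomes
  true when $3k$ is replaced by $3k+6$. The best previous upper bound
  was $6k+6$. As a consequence, the connectivity known to guarantee $k$
  edge-disjoint Steiner trees drops from $5k+4$ to $3k+6$.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A \emph{graph with terminals} is a pair $(G,T)$ consisting of a graph
$G$ and a set $T$ of at least two of its vertices. These vertices are
the \emph{terminals}, and all the others are \emph{non-terminals}. We
call $T$ \emph{$d$-edge-connected} in $G$ if at least $d$ edges have to
be deleted from $G$ to separate some two terminals.

A \emph{$T$-tree}, also known as a Steiner tree, is a tree in $G$
containing all the terminals. An open conjecture of Kriesell~\cite{K}
asserts that $2k$-edge-connectivity of $T$ guarantees $k$ edge-disjoint
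$T$-trees. Lau~\cite{L} was the first to show that connectivity linear
in $k$ is enough. His bound was lowered to $6.5k$ by West and
Wu~\cite{WW}, and to $5k+4$ by DeVos, McDonald and Pivotto~\cite{DMP}.

Our subject is a more restrictive way of joining the terminals, due to
West and Wu~\cite{WW}. A \emph{$T$-path} is a path between two distinct
terminals with no terminal in its interior. A family of $T$-paths with
ends in $U\subseteq T$ \emph{connects} $U$ if the graph on $U$ that has
one edge between the ends of each of the paths is connected. A
\emph{$T$-connector} is the union of a family of edge-disjoint
$T$-paths that connects $T$.

Let $f(k)$ be the least integer $d$ such that $G$ has $k$ edge-disjoint
$T$-connectors whenever $T$ is $d$-edge-connected in $G$. West and
Wu~\cite{WW} proved that $3k\leq f(k)\leq 10k$, and DeVos et
al.~\cite{DMP} improved the upper bound to $6k+6$. By a result of Frank,
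Kir\'aly and Kriesell~\cite{FKK}, connectivity $3k$ is sufficient if the
non-terminals form an independent set. West and Wu expected this to be
true in general.

\begin{conjecture}[\cite{WW}]\label{conj:ww}
  For every positive integer $k$, we have $f(k)=3k$.
\end{conjecture}

\v{C}ada, Kabela, Kaiser and Vr\'ana~\cite{CKKV} refuted
Conjecture~\ref{conj:ww}. Their main theorem gives infinitely many
counterexamples whenever $k$ is a power of two (including $k=1$), and
they outline an extension to all even $k$. This leaves open the case of
odd $k\geq 3$, and also the question of how far the conjecture is from
the truth. Our first result extends their theorem to all $k$.

\begin{theorem}\label{t:lower}
  For every positive integer $k$, there are infinitely many graphs with
  terminals $(G,T)$ such that
  \begin{enumerate}[label=(\arabic*)]
  \item $T$ is $3k$-edge-connected in $G$, and
  \item $G$ has no $k$ edge-disjoint $T$-connectors.
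  \end{enumerate}
\end{theorem}

Our second result shows that the connectivity in Theorem~\ref{t:lower}
cannot be increased by more than $5$.

\begin{theorem}\label{t:upper}
  Let $k$ be a positive integer. If $T$ is $(3k+6)$-edge-connected in
  $G$, then $G$ has $k$ edge-disjoint $T$-connectors.
\end{theorem}

Thus, for every $k\geq 1$,
\begin{equation*}
  3k+1\leq f(k)\leq 3k+6.
\end{equation*}
We do not determine the exact value of $f(k)$. Since every
$T$-connector contains a $T$-tree, we also improve the bound $5k+4$ in
Kriesell's problem for all $k\geq 2$.

\begin{corollary}
  If $T$ is $(3k+6)$-edge-connected in $G$, then $G$ has $k$
  edge-disjoint $T$-trees.
\end{corollary}

Section~\ref{sec:preliminaries} collects the notation and the known
results that we use. The counterexamples are built in
Section~\ref{sec:construction} and verified in Section~\ref{sec:lower}.
In Section~\ref{sec:matchings}, we use Ky Fan's lemma to find matchings
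that contain many disjoint bases of a matroid. This result is applied in
Section~\ref{sec:upper} to prove Theorem~\ref{t:upper}. The last two
sections are independent of Sections~\ref{sec:construction}
and~\ref{sec:lower}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}
\label{sec:preliminaries}

All graphs are finite and may have parallel edges, but no loops. We
write $[n]=\{1,\dots,n\}$. For a set $X$ of vertices, $\partial(X)$ is
the set of edges between $X$ and its complement, and
$d(X)=|\partial(X)|$. If $Q$ is a set of edges, then
$d_Q(X)=|\partial(X)\cap Q|$. We omit the brackets when $X$ is a single
vertex. A set $X$ \emph{separates} $T$ if both $X$ and its complement
contain a terminal. We use the standard inequalities
\begin{align}
  d(X\cap Y)+d(X\cup Y)&\leq d(X)+d(Y),\label{eq:sub}\\
  d(X\setminus Y)+d(Y\setminus X)&\leq d(X)+d(Y).\label{eq:posi}
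\end{align}
Both hold edge by edge: no edge contributes more to the left hand side
than to the right hand side.

The following operation comes from~\cite{CKKV}. Take disjoint graphs
with terminals $(G_1,T_1)$ and $(G_2,T_2)$, terminals $t_1\in T_1$ and
$t_2\in T_2$ of the same degree, and a pairing of the edges at $t_1$ with
the edges at $t_2$. To \emph{insert} $G_2$ at $t_1$ \emph{using} $t_2$,
replace each pair $u_1t_1$, $u_2t_2$ by an edge $u_1u_2$, and delete
$t_1$ and $t_2$. All the remaining terminals stay terminals. We identify
the new edge with each of the two edges it replaces, so that every edge
of $G_1$ or $G_2$ is also an edge of the result.

\begin{lemma}[{\cite[Lemma 2.1]{CKKV}}]\label{l:insert}
  If $t_i$ has degree $d$ and $T_i$ is $d$-edge-connected in $G_i$ for
  $i=1,2$, then the terminal set is $d$-edge-connected in the graph
  obtained by the insertion.
\end{lemma}
\begin{proof}
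  Let $X$ separate the terminals, and put $Y=V(G_2)\setminus\{t_2\}$.
  As $Y$ separates the terminals too, we may assume, after possibly
  complementing $X$, that both $X\setminus Y$ and $Y\setminus X$ contain
  a terminal. These sets separate $T_1$ in $G_1$ and $T_2$ in $G_2$,
  respectively. Since $d(Y)=d$, inequality~\eqref{eq:posi} gives
  $d(X)\geq d$.
\end{proof}

The proof of Theorem~\ref{t:upper} relies on four classical theorems. To
\emph{split off} two edges $zu$ and $zv$ means to delete them and, if
$u\neq v$, to add an edge $uv$.

\begin{theorem}[Mader~\cite{M}; see also~\cite{Fr}]\label{t:mader}
  Let $G$ be a connected graph with no cut-edge, and let $z$ be a vertex
  of degree $2$ or at least $4$. Then some two edges at $z$ can be split
  off without changing the maximum number of edge-disjoint paths between
  any two vertices other than $z$.
\end{theorem}

\begin{theorem}[Nash-Williams~\cite{NW}, Tutte~\cite{Tu}]\label{t:nwt}
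  A graph has $m$ edge-disjoint spanning trees if and only if for every
  partition of its vertex set into $p$ classes, at least $m(p-1)$ edges
  join different classes.
\end{theorem}

\begin{theorem}[Edmonds~\cite{E}]\label{t:edmonds}
  In a matroid with rank function $\rho$, a set $A$ is a union of $m$
  independent sets if and only if $|S|\leq m\rho(S)$ for all
  $S\subseteq A$.
\end{theorem}

Let $\DD_n$ be the set of ordered pairs $(A,B)$ of disjoint subsets of
$[n]$, not both empty, ordered by inclusion in both coordinates. Ky
Fan's lemma, applied to the barycentric subdivision of the boundary of
the $n$-dimensional cross-polytope, gives the following. (It also gives
information about the signs of the labels, which we do not need.)

\begin{theorem}[Fan~\cite{Fan}]\label{t:fan}
  Let $\mu:\DD_n\to\ZZ\setminus\{0\}$ satisfy $\mu(B,A)=-\mu(A,B)$, and
  suppose that no two comparable pairs have labels with sum zero. Then
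  $\DD_n$ contains a chain of $n$ pairs whose labels have distinct
  absolute values.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The construction}
\label{sec:construction}

Fix $k\geq 1$. A graph with terminals is \emph{admissible} if its
terminals have degree $3k$, its non-terminals have degree $3$, and its
terminal set is $3k$-edge-connected. One example is $K_{3,3k}$ with the
class of size three as terminals. By Lemma~\ref{l:insert}, inserting an
admissible graph into another one gives an admissible graph.

We build the counterexamples in four steps. The last step is adapted
from~\cite{CKKV}. Steps 2 and 3 replace the recursive part of that
construction, which uses bundles of $\frac32k$ edges and therefore needs
$k$ to be even.

\textbf{Step 1.} For $n\geq 4$ and $m\geq 1$, the \emph{ring} $R(n,m)$
has terminal set $\ZZ_n$ and, for each $i\in\ZZ_n$, it has $m$
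non-terminals adjacent to $i-1$, $i$ and $i+1$.

For a nonempty proper subset $U$ of $\ZZ_n$, let $\beta(U)$ be the
number of those $i$ for which $\{i-1,i,i+1\}$ meets both $U$ and its
complement. Equivalently, $\beta(U)$ counts the vertices of the cycle
$\ZZ_n$ that are incident with an edge of this cycle leaving $U$. Hence
$\beta(U)\geq 3$, and $\beta(U)\geq 4$ if $2\leq|U|\leq n-2$. Every
vertex set $X$ of the ring with $X\cap\ZZ_n=U$ satisfies
$d(X)\geq m\beta(U)$. In particular, $R(n,k)$ is admissible.

\textbf{Step 2.} In this step and the next one, assume that $k\geq 2$.
Let $S$ be the cubic graph on $\ZZ_{10}$ in which each $i\in[3]$ is
joined to $0$, $i+3$ and $i+6$, and $i+3$ is joined to $i+6$ by two
parallel edges. The cut-edges of $S$ are precisely the three edges at
$0$, so $S$ has no $2$-factor. Let $S^+$ be the ring $R(10,k-1)$ with the
edges of $S$ added.

\textbf{Step 3.} Put $p_1=\lfloor(3k-3)/2\rfloor$ and
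$p_2=\lceil(3k-3)/2\rceil$. The graph $J$ has four terminals
$w,x_1,x_2,y$, two non-terminals $z_1,z_2$, and the following edges:
\begin{itemize}
\item $p_i$ edges between $w$ and $x_i$, for $i=1,2$,
\item $p_{3-i}+1$ edges between $x_i$ and $y$, for $i=1,2$,
\item one edge $wy$,
\item one edge from each of $z_1,z_2$ to each of $w,x_1,x_2$.
\end{itemize}
The edges $wy$, $wz_1$ and $wz_2$ are \emph{special}, and the other
$3k-3$ edges at $w$ are \emph{ordinary}. Insert a copy of $J$, using
$w$, at every terminal of $S^+$, always pairing the special edges with
the edges of $S$. Call the result $(G^*,T^*)$.

If $k=1$, we instead let $G^*$ be the Petersen graph and put
$T^*=V(G^*)$.

\textbf{Step 4.} Choose a terminal $r\in T^*$, and insert $K_{3,3k}$ at
every other terminal of $G^*$. Each of these terminals is thereby
replaced with a copy of $K_{2,3k}$ containing two terminals. As
in~\cite{CKKV}, its vertex set is called an \emph{atom}. For
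$n>2k(2k+1)$, obtain $(G_n,T_n)$ by inserting a copy of the resulting
graph, using $r$, at every terminal of $R(n,k)$. The pairings in this
step are arbitrary.

\begin{observation}\label{o:admissible}
  The graph with terminals $(G_n,T_n)$ is admissible.
\end{observation}
\begin{proof}
  The Petersen graph is $3$-edge-connected, so it is enough to check
  that $S^+$ and $J$ are admissible for $k\geq 2$. The degrees are as
  required.

  Consider a cut of $S^+$ that splits the terminals into nonempty sets
  $U$ and $\ZZ_{10}\setminus U$. Its size is at least
  $(k-1)\beta(U)+s$, where $s\geq 1$ is the number of edges of $S$
  leaving $U$. If $|U|\in\{1,9\}$, this equals $3k$. Otherwise, if
  $s\geq 2$, it is at least $4(k-1)+2\geq 3k$. If $s=1$, then $U$ or its
  complement is $\{i,i+3,i+6\}$ for some $i\in[3]$. In this case
  $\beta(U)=9$, and $9(k-1)+1\geq 3k$.

  In $J$, a non-terminal contributes at least one edge to each cut that
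  separates its neighbours. So a cut that separates one terminal from
  the other three has at least $3k$ edges. A cut that separates
  $\{w,y\}$ from $\{x_1,x_2\}$ has at least $6k-2$ edges. Finally, a cut
  that separates $\{w,x_{3-i}\}$ from $\{x_i,y\}$ has at least
  $p_i+(p_i+1)+1+2\geq 3k$ edges.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{t:lower}}
\label{sec:lower}

Call a set $Q\subseteq E(G^*)$ a \emph{core} if
\begin{enumerate}[label=(C\arabic*)]
\item $d_Q(t)=2k$ for every terminal $t$,
\item $d_Q(z)\leq 2$ for every non-terminal $z$,
\item $d_Q(X)\geq 2k$ for every set $X$ that separates $T^*$.
\end{enumerate}
There are infinitely many choices of $n$ in step 4. Theorem~\ref{t:lower}
therefore follows from Observation~\ref{o:admissible} and the two lemmas
below.

\begin{lemma}\label{l:nocore}
  The graph $G^*$ has no core.
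\end{lemma}
\begin{proof}
  For $k=1$, a core would be a Hamilton cycle of the Petersen graph. Let
  $k\geq 2$ and suppose that $Q$ is a core. In the copy of $J$ inserted
  at $i\in\ZZ_{10}$, let $Q$ contain $o_i$ ordinary edges and $s_i$
  special edges. Applying (C3) to the vertex set of this copy of $J-w$,
  we get
  \begin{equation}\label{eq:plus}
    o_i+s_i\geq 2k.
  \end{equation}
  Now count the edges of $Q$ between $\{x_1,x_2\}$ and $\{y,z_1,z_2\}$
  in this copy. By (C1) at $x_1$ and $x_2$, there are $4k-o_i$ of them.
  By (C1) at $y$ and (C2) at $z_1$ and $z_2$, there are at most
  $2k+4-s_i$. Thus
  \begin{equation}\label{eq:minus}
    o_i-s_i\geq 2k-4.
  \end{equation}
  Adding the two inequalities gives $o_i\geq 2k-2$.

  Every ordinary edge is incident with one of the $10(k-1)$
  non-terminals of $S^+$, so $\sum_i o_i\leq 20(k-1)$ by (C2). It follows
  that $o_i=2k-2$ for all $i$, and then $s_i=2$ by~\eqref{eq:plus}
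  and~\eqref{eq:minus}. This makes $Q\cap E(S)$ a $2$-factor of $S$, a
  contradiction.
\end{proof}

The next lemma is a version of~\cite[Lemma 4.2]{CKKV}, and the idea of
averaging over the atoms is taken from there.

\begin{lemma}\label{l:core}
  If $G_n$ has $k$ edge-disjoint $T_n$-connectors, then $G^*$ has a
  core.
\end{lemma}
\begin{proof}
  From each connector, keep only a family of $T_n$-paths that represents
  a spanning tree on $T_n$, and let $\PP$ be the set of all the paths
  kept. For every nonempty $U\subseteq T_n$, at most $k(|U|-1)$ paths of
  $\PP$ have both ends in $U$, with equality for $U=T_n$.

  A non-terminal has degree $3$, so it lies on at most one path of
  $\PP$. Consequently, a path that joins the two terminals $x,y$ of an
  atom can be replaced by $xzy$, where $z$ is its second vertex. Make all
  such replacements, and let $Q$ be the set of edges used by $\PP$.

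  Consider an atom $A$. Let $a$ paths of $\PP$ have both ends in $A$, and
  let $b$ paths have exactly one end in $A$. Any path through a
  non-terminal of $A$ ends at a terminal of $A$, and so $d_Q(A)=b$. We
  have $a\leq k$. We also have $a+b\leq 3k$, since each of these paths
  uses a non-terminal of $A$. Hence the number $2a+b$ of path ends in $A$
  is at most $4k$. Call $A$ \emph{full} if equality holds; then $a=k$ and
  $d_Q(A)=2k$.

  Every terminal of $G_n$ lies in an atom. If there are $N$ atoms, then
  the total number of path ends is $2k(2N-1)=4kN-2k$, so all but at most
  $2k$ atoms are full. Call $i\in\ZZ_n$ \emph{good} if all the atoms in
  the copy inserted at $i$ are full. At least $n-2k$ indices are good.

  Let $W=V(G^*)\setminus\{r\}$. For $X\subseteq W$, let $X^i$ be the
  corresponding set in the copy inserted at $i$, with each terminal
  replaced by its atom. Suppose that $i$ is good and $X$ contains
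  $p\geq 1$ terminals. Then $X^i$ contains $4kp$ path ends, while at most
  $k(2p-1)$ paths have both ends in $X^i$. Therefore
  \begin{equation}\label{eq:cut}
    d_Q(X^i)\geq 4kp-2k(2p-1)=2k.
  \end{equation}

  Each edge leaving a set $W^i$ is incident with one of the $kn$
  non-terminals of $R(n,k)$, so $\sum_i d_Q(W^i)\leq 2kn$. The choice of
  $n$ gives $(2k+1)(n-2k)>2kn$. Hence $d_Q(W^i)=2k$ for some good $i$.

  Identify the edges of $G^*$ with the corresponding edges of this copy,
  and restrict $Q$ to them. We have verified (C1) both at $r$ and at the
  other terminals, and (C2) is clear. Property (C3) follows
  from~\eqref{eq:cut}, applied to the side of the cut that avoids $r$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Matchings containing many bases}
\label{sec:matchings}

For a matroid with rank function $\rho$, let $\rho_m(A)$ denote the
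largest size of a subset of $A$ that is a union of $m$ independent sets.
A subset of a linearly ordered set is \emph{stable} if it contains no two
consecutive elements.

Aharoni et al.~\cite{AAB} and Alishahi and Meunier~\cite{AM} found stable
sets containing nearly half of each class of a given partition. The
following lemma is a result of this kind for an arbitrary matroid. Our
labelling is modelled on the one in~\cite{AM}, with flats in place of the
classes and Fan's lemma in place of Tucker's.

\begin{lemma}\label{l:halving}
  Let $M$ be a matroid on a linearly ordered set $E$, and let $m\geq 1$.
  There are stable sets $A,B\subseteq E$ such that
  \begin{equation*}
    \rho_m(A)+\rho_m(B)\geq\rho_{2m+2}(E)-2\rho(E).
  \end{equation*}
\end{lemma}
\begin{proof}
  \setcounter{cclaim}{0}
  Put $q=m+1$. A set that is stable in a subset of $E$ is stable in $E$.
  We may therefore restrict $M$ to a largest union of $2q$ independent
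  sets, and assume that $E=[n]$ with $n=\rho_{2q}(E)$. The case $n=0$ is
  trivial. Now $M$ has no loops, and
  \begin{equation}\label{eq:sparse}
    |F|\leq 2q\rho(F)\quad\text{for all }F\subseteq E.
  \end{equation}

  Say that a set $A$ \emph{fills} a flat $F$ if $A$ contains $q$ disjoint
  bases of $F$.

  \begin{claim}\label{cl:join}
    If $A$ fills $F$ and $A'$ fills $F'$, then $A\cup(A'\setminus F)$
    fills the closure of $F\cup F'$.
  \end{claim}
  \begin{claimproof}
    Let $I_1,\dots,I_q\subseteq A$ be disjoint bases of $F$, and let
    $I'_1,\dots,I'_q\subseteq A'$ be disjoint bases of $F'$. The sets
    $I_j\cup(I'_j\setminus F)$ are disjoint, and each of them spans
    $F\cup F'$.
  \end{claimproof}

  Every set fills the empty flat. By Claim~\ref{cl:join}, there is a
  unique maximal flat $\varphi(A)$ filled by $A$, and $A\subseteq A'$
  implies $\varphi(A)\subseteq\varphi(A')$.

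  \begin{claim}\label{cl:chain}
    There is a sequence of pairs of disjoint sets $(A_i,B_i)$,
    $0\leq i\leq n$, starting with $(\emptyset,\emptyset)$ and adding one
    element to one of the sets in each step, and there is an index $s$,
    such that
    \begin{enumerate}[label=(\roman*)]
    \item $A_s$ and $B_s$ are stable and
      $\varphi(A_s)=\varphi(B_s)=\emptyset$,
    \item in each step after $s$, the value of $\varphi$ on the set that
      receives the new element strictly increases.
    \end{enumerate}
  \end{claim}
  \begin{claimproof}
    Fix a linear order of the flats. Call a pair $(A,B)$ \emph{plain} if
    $\varphi(A)=\varphi(B)=\emptyset$. We define a labelling $\mu$ of
    $\DD_n$.

    If $(A,B)$ is plain, list $A\cup B$ in increasing order and divide
    the list into maximal \emph{blocks} of successive elements from the
    same set. Let $|\mu(A,B)|$ be the number of blocks, and make the sign
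    positive if and only if the first block lies in $A$.

    If $(A,B)$ is not plain, let
    \begin{equation*}
      |\mu(A,B)|=n+\rho(\varphi(A))+\rho(\varphi(B))>n.
    \end{equation*}
    When $\varphi(A)\neq\varphi(B)$, the sign is positive if and only if
    $\varphi(A)$ precedes $\varphi(B)$. When
    $\varphi(A)=\varphi(B)=F$, both $A$ and $B$ contain at least
    $q\rho(F)$ elements of $F$, so $F\subseteq A\cup B$
    by~\eqref{eq:sparse}. In this case the sign is positive if and only
    if $\min F\in A$.

    In all cases $\mu(B,A)=-\mu(A,B)$. Consider two comparable pairs with
    the same value of $|\mu|$. Either both are plain, or neither is. If
    both are plain, then their signs agree, since otherwise the larger
    pair would have more blocks. If neither is plain, then they have the
    same ordered pair of flats by the monotonicity of $\varphi$, and
    again their signs agree.

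    Theorem~\ref{t:fan} gives a chain $(A_i,B_i)$, $i\in[n]$, on which
    $|\mu|$ is injective. Necessarily $|A_i\cup B_i|=i$. Put
    $A_0=B_0=\emptyset$, and let $s\geq 0$ be the last index of a plain
    pair. For $i\in[s]$, the $i$-th pair is plain and has between $1$ and
    $i$ blocks. These numbers are distinct, so the $i$-th pair has
    exactly $i$ blocks. Thus the elements of $A_s$ and $B_s$ alternate,
    which proves (i). The sum $\rho(\varphi(A_i))+\rho(\varphi(B_i))$ is
    zero for $i=s$, is nondecreasing, and takes distinct positive values
    for $i>s$. This proves (ii).
  \end{claimproof}

  \begin{claim}\label{cl:loss}
    We have $\rho_m(A_s)\geq|A_n|-\rho(E)$ and
    $\rho_m(B_s)\geq|B_n|-\rho(E)$.
  \end{claim}
  \begin{claimproof}
    By symmetry, we only prove the first inequality. Let $a_1,\dots,a_t$
    be the elements of $A_n$ in the order in which they were added. Put
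    $C_i=\{a_1,\dots,a_i\}$, $F_i=\varphi(C_i)$ and $h=|A_s|$, so that
    \begin{equation*}
      \emptyset=F_0=\dots=F_h\subsetneq F_{h+1}\subsetneq\dots
      \subsetneq F_t.
    \end{equation*}
    Let $i>h$. Since $C_{i-1}$ does not fill $F_i$, we have $a_i\in F_i$.
    By Claim~\ref{cl:join}, the set $C_{i-1}\cup(C_i\setminus F_{i-1})$
    does fill $F_i$, so $a_i\notin F_{i-1}$. The last relation trivially
    holds for $i\leq h$ as well.

    We show by induction that each $C_i$ is a union of $q$ independent
    sets. If this first fails for $C_i$, then by Theorem~\ref{t:edmonds}
    there is a set $Z\subseteq C_i$ with $|Z|>q\rho(Z)$, and $a_i\in Z$.
    The set $Z\setminus\{a_i\}$ has at least $q\rho(Z)$ elements and can
    be partitioned into $q$ independent sets, so each of them is a basis
    of $Z$. Hence $C_{i-1}$ fills the closure of $Z$, and
    $a_i\in F_{i-1}$, a contradiction.

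    Partition $C_t=A_n$ into independent sets $I_1,\dots,I_q$. Since
    $|C_t\cap F_i|\geq q\rho(F_i)$, every $I_j\cap F_i$ is a basis of
    $F_i$. Exchanging $I_j\cap F_i$ with $I_q\cap F_i$ therefore gives
    another partition into independent sets. For $i=t,t-1,\dots,h+1$ in
    turn, use such an exchange, if necessary, to move $a_i$ into $I_q$.
    The later exchanges do not affect $a_i$, because $a_i\notin F_{i-1}$.
    At the end, $I_1\cup\dots\cup I_m\subseteq A_s$ and
    $|I_q|\leq\rho(E)$, and the inequality follows.
  \end{claimproof}

  As $|A_n|+|B_n|=n$, the sets $A_s$ and $B_s$ have the required
  property.
\end{proof}

We now apply Lemma~\ref{l:halving} repeatedly. The losses form a
geometric series, as in the digit-by-digit rounding of Lov\'asz, Spencer
and Vesztergombi~\cite{LSV}.

\begin{theorem}\label{t:matching}
  Let $k\geq 1$, and let $\Gamma$ be a $3$-edge-colourable graph with no
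  cycle of length greater than $3$. If a matroid $M$ on $E(\Gamma)$ has
  $3k+6$ disjoint bases, then some matching of $\Gamma$ contains $k$
  disjoint bases of $M$.
\end{theorem}
\begin{proof}
  Let $R$ be the rank of $M$. Put $m_j=2^j(k+2)-2$, so that $m_0=k$ and
  $m_j=2m_{j-1}+2$. A \emph{$j$-list} is a sequence of $2^j$ matchings of
  $\Gamma$. The disjoint union $E$ of its members carries a matroid of
  rank at most $R$, obtained from $M$ by treating copies of the same edge
  as parallel elements. The \emph{deficiency} of the list is the
  nonnegative integer $m_jR-\rho_{m_j}(E)$.

  Suppose that $j\geq 1$ and that there is a $j$-list of deficiency
  $\delta$. We construct a $(j-1)$-list of deficiency at most $\delta/2$.
  Group the matchings into pairs. The two matchings of a pair form a
  graph, in which a common edge is taken twice. Each component of this
  graph is a path or an even cycle, and by the assumption on $\Gamma$
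  such a cycle has length $2$. We can thus order the edges of the pair so
  that any two with a common vertex are consecutive. Concatenate these
  orders to an order of $E$. A stable subset of $E$ selects a matching of
  $\Gamma$ from each pair, so it is a $(j-1)$-list. By
  Lemma~\ref{l:halving}, some stable set $A$ satisfies
  \begin{equation*}
    \rho_{m_{j-1}}(A)\geq\frac{(m_jR-\delta)-2R}{2}
    =m_{j-1}R-\frac{\delta}{2},
  \end{equation*}
  as required.

  Fix a proper $3$-edge-colouring of $\Gamma$. Form a $j$-list by taking
  each colour class $\lfloor 2^j/3\rfloor$ times and padding with empty
  matchings. Its union contains
  \begin{equation*}
    3(k+2)\lfloor 2^j/3\rfloor\geq(2^j-2)(k+2)\geq m_j-2(k+2)
  \end{equation*}
  disjoint independent sets of size $R$. Its deficiency is therefore at
  most $2(k+2)R$, whatever the value of $j$. Choose $j$ with
  $2^j>2(k+2)R$ and halve the list $j$ times. We obtain a single matching
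  whose deficiency is less than $1$, and hence zero. This matching
  contains $k$ disjoint bases of $M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{t:upper}}
\label{sec:upper}

Throughout this section, $\lambda=3k+6$. As in~\cite{L,WW,DMP}, we reduce
the non-terminals to degree $3$ and decompose the graph along the
smallest cuts that separate $T$. Those papers extend a packing across one
cut at a time. We instead treat all the pieces at once, by means of
Theorem~\ref{t:matching}. It is convenient to start with a rooted
statement.

\begin{lemma}\label{l:rooted}
  Let $T$ be $\lambda$-edge-connected in $G$, let every terminal have
  degree $\lambda$, and let $r\in T$. Then there are $k$ families of
  $T$-paths, each connecting $T\setminus\{r\}$, such that all the paths
  are pairwise edge-disjoint.
\end{lemma}
\begin{proof}
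  \setcounter{cclaim}{0}
  Take a counterexample with $|V(G)|+|E(G)|$ minimum. A set
  $X\subseteq V(G)\setminus\{r\}$ that contains a terminal has
  $d(X)\geq\lambda$. Call such a set \emph{tight} if $d(X)=\lambda$.

  \begin{claim}\label{cl:minimal}
    Every edge lies in $\partial(X)$ for some tight set $X$, and every
    non-terminal has degree $3$.
  \end{claim}
  \begin{claimproof}
    Suppose that deleting an edge or a non-terminal, or splitting off two
    edges at a non-terminal, keeps $T$ $\lambda$-edge-connected. Then the
    terminals still have degree $\lambda$, so the smaller graph has the
    required paths. A path that uses an edge created by the splitting
    corresponds to a trail in $G$, which contains a $T$-path with the
    same ends. So $G$ has the required paths too, a contradiction.

    This proves the first assertion, and it shows that $G$ is connected
    and has no cut-edge. The second assertion now follows from
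    Theorem~\ref{t:mader}.
  \end{claimproof}

  Two sets \emph{overlap} if they intersect and neither contains the
  other. Let $\LL$ be a maximal family of tight sets no two of which
  overlap. It contains $V(G)\setminus\{r\}$, and its minimal members are
  the sets $\{t\}$ with $t\in T\setminus\{r\}$. The next claim is proved
  by a standard uncrossing argument (cf.~\cite{J}).

  \begin{claim}\label{cl:uncross}
    Every edge lies in $\partial(X)$ for some $X\in\LL$.
  \end{claim}
  \begin{claimproof}
    Given an edge $e$, choose a tight set $X$ with $e\in\partial(X)$ that
    overlaps as few members of $\LL$ as possible. If it overlaps none,
    then $X\in\LL$ by maximality. Suppose that it overlaps $Y\in\LL$. If
    $X\cap Y$ contains a terminal, put $X'=X\cap Y$ and $X''=X\cup Y$.
    Otherwise put $X'=X\setminus Y$ and $X''=Y\setminus X$. In both
    cases, each of $X',X''$ contains a terminal and avoids $r$.
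    By~\eqref{eq:sub} or~\eqref{eq:posi}, both sets are tight and every
    edge contributes equally to the two sides of the inequality. Hence
    $e\in\partial(X')\cup\partial(X'')$.

    A member of $\LL$ that does not overlap $X$ either contains
    $X\cup Y$, or is disjoint from it, or lies within one of $X\cap Y$,
    $X\setminus Y$ and $Y\setminus X$. It therefore overlaps neither $X'$
    nor $X''$. The set $Y$ does not overlap them either. So both $X'$ and
    $X''$ overlap fewer members of $\LL$ than $X$ does, a contradiction.
  \end{claimproof}

  The \emph{children} of a non-minimal set $X\in\LL$ are the maximal
  members of $\LL$ properly contained in $X$. They are disjoint and cover
  $X\cap T$. For a non-terminal $z$, let $X_z$ be the smallest member of
  $\LL$ containing $z$.

  \begin{claim}\label{cl:three}
    The three edges at a non-terminal $z$ lead to three different sets
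    among the children of $X_z$ and the complement of $X_z$.
  \end{claim}
  \begin{claimproof}
    If a neighbour $z'$ of $z$ lies in $X_z$ but in none of its children,
    then $z$ and $z'$ belong to the same members of $\LL$, contrary to
    Claim~\ref{cl:uncross}. If two edges lead from $z$ to a child $Y$,
    then $d(Y\cup\{z\})<\lambda$. If two edges at $z$ leave $X_z$, then
    $d(X_z\setminus\{z\})<\lambda$. Both contradict the connectivity of
    $T$.
  \end{claimproof}

  An edge at a non-terminal $z$ is \emph{upward at $z$} if it leaves
  $X_z$, and \emph{downward at $z$} otherwise. By Claim~\ref{cl:three},
  $z$ has two or three downward edges, and we call it \emph{binary} or
  \emph{ternary} accordingly. We will use the following consequence of
  the definitions.
  \begin{itemize}
  \item[($*$)] If $uv$ is an edge, $v$ is a non-terminal, and some
    $Y\in\LL$ contains $v$ but not $u$, then $X_v\subseteq Y$, the vertex
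    $v$ is binary, and $uv$ is its upward edge.
  \end{itemize}
  In particular, no edge is downward at both of its ends.

  Let $X\in\LL$ be non-minimal. An \emph{$X$-link} is a path of one of
  the following two kinds:
  \begin{itemize}
  \item a \emph{short} link is an edge between two different children of
    $X$,
  \item a \emph{long} link consists of two downward edges at a
    non-terminal $z$ with $X_z=X$.
  \end{itemize}
  Every short link is taken in \emph{two copies}, regarded as different
  links. A ternary vertex is the middle vertex of three links. A binary
  vertex $z$ is the middle vertex of one link, denoted by $L_z$.

  The ends of an $X$-link lie in different children of $X$, so $X$ is the
  smallest member of $\LL$ containing them. Note that an edge that is
  downward at $z$ is not a short link: the smallest member of $\LL$
  containing its ends is $X_z$, and $z$ lies in no child of $X_z$. Let
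  $H_X$ be the graph whose vertices are the children of $X$ and whose
  edges are the $X$-links, each joining the children that contain its
  ends. The following count is similar to one in~\cite{FKK}.

  \begin{claim}\label{cl:trees}
    Each graph $H_X$ has $\lambda$ edge-disjoint spanning trees.
  \end{claim}
  \begin{claimproof}
    Partition the children of $X$ into $p$ classes, and let $Z$ be the
    set of non-terminals $z$ with $X_z=X$. By Claim~\ref{cl:three}, $Z$
    is independent. Let $U_i$ consist of the union of the $i$-th class
    and of those vertices of $Z$ that have at least two neighbours in
    this union. The sets $U_1,\dots,U_p$ are disjoint. Let $c$ be the
    number of edges joining two different sets $U_i$, and suppose that
    $b$ binary and $t$ ternary vertices of $Z$ lie in no $U_i$. Then
    \begin{equation*}
      2c+b+3t=\sum_{i=1}^p d(U_i)-d(X)\geq\lambda(p-1).
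    \end{equation*}

    An edge counted by $c$ is either a short link, or the only edge
    leaving $U_i$ at a ternary vertex of $Z\cap U_i$, for some $i$. In
    both cases it lies in two $X$-links that join different classes. Each
    vertex counted by $b$ gives one such link, and each vertex counted by
    $t$ gives three. All these links are distinct, so the claim follows
    from Theorem~\ref{t:nwt}.
  \end{claimproof}

  Let $M$ be the direct sum of the cycle matroids of the graphs $H_X$.
  Its elements are all the links, and by Claim~\ref{cl:trees} it has
  $\lambda$ disjoint bases.

  We next define a second graph $\Gamma$ whose edges are the links. An
  \emph{arc} $(u,v)$ is an edge $uv$ of $G$ directed from $u$ to $v$;
  parallel edges give different arcs. The \emph{port} of $(u,v)$ is the
  vertex $u$ if $u$ is binary and $uv$ is downward at $u$. Otherwise, the
  port is the arc itself. The vertices of $\Gamma$ are the ports, and
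  \begin{enumerate}[label=(\alph*)]
  \item each copy of a short link $uv$ joins the ports $(u,v)$ and
    $(v,u)$,
  \item a long link $uzv$ with $z$ ternary joins the ports $(z,u)$ and
    $(z,v)$,
  \item for a binary vertex $z$ with upward edge $uz$, the link $L_z$
    joins the port $z$ to the port of $(u,z)$.
  \end{enumerate}
  Every link has two \emph{end-arcs}, namely its arcs directed into its
  ends. In all three cases, a link is incident in $\Gamma$ with the port
  of each of its end-arcs. (In case (c), both of these ports are $z$.)

  \begin{claim}\label{cl:gamma}
    The graph $\Gamma$ is $3$-edge-colourable and has no cycle of length
    greater than $3$.
  \end{claim}
  \begin{claimproof}
    The links of types (a) and (b) form vertex-disjoint cycles of lengths
    $2$ and $3$. A port that is an arc $(u,v)$ is incident with at most
    two of these links, and with no link of type (c) except possibly
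    $L_v$. A port that is a binary vertex $z$ is incident only with $L_z$
    and with at most two links $L_v$, where $zv$ is downward at $z$ and
    thus $X_v\subsetneq X_z$. So $\Gamma$ has maximum degree at most $3$.

    Colour the cycles above, and then add the links $L_z$ in order of
    nonincreasing $|X_z|$. The port $z$ is isolated just before $L_z$ is
    added. Hence no new cycle arises, and one of the three colours is
    available for $L_z$.
  \end{claimproof}

  By Theorem~\ref{t:matching}, some matching $N$ of $\Gamma$ contains $k$
  disjoint bases of $M$.

  \begin{claim}\label{cl:extend}
    The links in $N$ can be extended to pairwise edge-disjoint $T$-paths
    in such a way that the extension of an $X$-link joins the same two
    children of $X$ as the link itself.
  \end{claim}
  \begin{claimproof}
    Let $L\in N$ be an $X$-link, let $(u,v)$ be one of its end-arcs, and
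    let $Y$ be the child of $X$ containing $v$. If $v$ is a terminal, this
    end needs no extension. Otherwise, by ($*$), $v$ is binary with upward
    edge $uv$. The links $L$ and $L_v$ are distinct and both are incident
    with the port of $(u,v)$, so $L_v\notin N$.

    Suppose, in general, that the path has reached a binary vertex $v$
    along its upward edge, and that $L_v\notin N$. Let $vv_1$ and $vv_2$
    be the downward edges at $v$. By ($*$), each $v_i$ is either a
    terminal or a binary vertex with upward edge $vv_i$. In the latter
    case, $L_{v_i}$ is incident with the port $v$. Since $N$ is a
    matching, we can choose $i$ so that $v_i$ is a terminal or
    $L_{v_i}\notin N$. Add the edge $vv_i$, and continue until a terminal
    is reached. The sets $X_v$ strictly decrease and lie in $Y$, so this
    produces a path within $Y$. Extending both ends, we turn $L$ into a
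    $T$-path $P_L$.

    Two distinct links with a common edge of $G$ are either the two copies
    of a short link, or two links with the same ternary middle vertex. In
    both cases they are adjacent in $\Gamma$, so the links in $N$ are
    edge-disjoint in $G$. An edge added in an extension is downward at a
    binary vertex $v$ with $L_v\notin N$. The only link containing it is
    $L_v$, so it lies in no link of $N$.

    It follows that any common edge $e$ of $P_L$ and $P_{L'}$, where
    $L\neq L'$, was added in both extensions. Choose such an edge $e$ as
    close to $L$ on $P_L$ as possible, and let $v$ be the unique end at
    which $e$ is downward. Both paths reached $v$ along its upward edge.
    This is a common edge that precedes $e$ on $P_L$, a contradiction.
  \end{claimproof}

  Consider one of the $k$ disjoint bases contained in $N$. It consists of
  a spanning tree of each graph $H_X$. By Claim~\ref{cl:extend} and
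  induction on $|X|$, for every $X\in\LL$ the extensions of its
  $Y$-links with $Y\subseteq X$ connect $T\cap X$. Taking
  $X=V(G)\setminus\{r\}$, we see that the $k$ bases give $k$ families as
  in the statement of the lemma. This contradicts the choice of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
  For each $t\in T$, add a new vertex $t'$ joined to $t$ by $\lambda$
  parallel edges. Add one more vertex $r$, joined by $\lambda$ parallel
  edges to an arbitrary vertex of $T$. In the resulting graph, the set
  $T'$ of new vertices is $\lambda$-edge-connected, and all its members
  have degree $\lambda$. Lemma~\ref{l:rooted} gives $k$ families of
  $T'$-paths, each connecting $T'\setminus\{r\}$, with all the paths
  edge-disjoint.

  Deleting the ends of such a path from $s'$ to $t'$ leaves a path from
  $s$ to $t$ in $G$. Cut this path into $T$-paths at its internal vertices
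  that belong to $T$. Each of the $k$ families then becomes a family of
  $T$-paths that connects $T$, and their unions are $k$ edge-disjoint
  $T$-connectors in $G$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
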